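\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Out{Out}
\DeclareMathOperator\Jac{Jac}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\Fil{Fil}
\DeclareMathOperator\dlog{dlog}
\def\X{\mathcal C}
\def\Y{\mathcal Y}
\def\J{\mathcal J}
\def\B{\mathcal B}
\def\G{\mathcal G}
\def\OO{\mathcal O}
\def\LL{\mathcal L}
\def\P{\mathbb P}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\ol#1{\overline{#1}}
\def\<{\langle} \def\>{\rangle}

\title[Finiteness of CM curves with many automorphisms]{Finiteness of curves with many automorphisms and CM Jacobians in each signature}
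\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Oort asked which curves with many automorphisms have Jacobians with complex multiplication. We prove that in each signature only finitely many do. In particular, only finitely many Hurwitz curves have CM. As a consequence, for every $\epsilon>0$ there are only finitely many CM curves, of all genera $g\geq 2$ together, with at least $(12+\epsilon)(g-1)$ automorphisms. The Fermat curves show that the constant $12$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

A smooth projective complex curve $\X$ of genus $g$ is a \emph{CM curve} if $\End(\Jac\X)\otimes\Q$ has a commutative semisimple subalgebra of dimension $2g$. The standard examples of large genus are the Fermat curves and their quotients, whose endomorphisms come from a group action. Oort \cite{Oort} asked how far this phenomenon extends among the curves with \emph{many automorphisms}. These are the curves of genus $g\ge2$ for which $\X\to\X/\Aut(\X)$ is a cover of $\P^1$ with three branch points. The three ramification indices form the \emph{signature} of $\X$.

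Wolfart \cite{Wolfart} settled the question for $g\le4$ and for abelian covers, and Streit \cite{Streit} gave a character-theoretic condition which implies CM. M\"uller and Pink \cite{MP} decided all hyperelliptic cases, and Obus and Shaska \cite{OS} all superelliptic ones. Certain metacyclic, dicyclic and related groups are treated in \cite{CLR,RC,Yang}, and Heisenberg groups in \cite{Noulas}. All of these classifications start from explicit equations or from an explicit family of groups. Obus and Shaska suggest turning next to curves whose automorphism group is large compared with the genus. There no such description is available. Already the groups of \emph{Hurwitz curves}, for which $|\Aut(\X)|=84(g-1)$, include all large alternating groups \cite{Conder}. As far as we know, it was open whether infinitely many Hurwitz curves have CM.

We prove that \emph{in each signature, only finitely many curves with many automorphisms have CM} (Theorem \ref{Tmain}). There is no hypothesis on the group. This determines the asymptotic form of the Hurwitz bound for CM curves (Corollary \ref{Cmain}):
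\[
\limsup_{\X\text{ CM},\ g(\X)\to\infty}\ \frac{|\Aut(\X)|}{g(\X)-1}=12 .
\]

The main tool is a new obstruction to CM. Let $\X\to\P^1$ be a Galois cover with group $G$ and three branch points, and let $d$ be the least positive degree of a $G$-invariant divisor class on $\X$. It is elementary that $d$ is large when $G$ is large and the signature is fixed. We show that if $\X$ has CM, then for every prime $\ell$
\begin{equation}\label{Eintro}
v_\ell(d)\le w(P)+\frac1{\ell-1},
\end{equation}
where $P$ is a Sylow $\ell$-subgroup of $G$; see Theorem \ref{Tkey}. The \emph{weight} $w(P)$ depends on the exponents, but not on the ranks, of the abelian layers of $P$. For the proof we extend Fontaine's $\ell$-adic integration \cite{Fontaine} from the Tate module to all of $\Pic(\X)$. This gives one half of the Hodge--Tate decomposition with controlled denominators. For a CM curve, the complex conjugate place supplies the other half. The bound \eqref{Eintro} does not involve the signature. It shows, for instance, that $A_n$ and $S_n$ with $n\ge15$ never occur (Corollary \ref{Calt}).

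Inequality \eqref{Eintro} does not rule out large cyclic covers of a fixed curve. We exclude these in Section \ref{Sabelian}, by combining Raynaud's theta divisor \cite{Raynaud} with an obstruction modulo $p^2$. The latter is a variant, allowing non-ordinary reduction, of the obstruction of Dwork and Ogus \cite{DO}, which de Jong and Noot \cite{dJN} applied to Coleman's conjecture. Section \ref{Ssimple} deals with non-abelian chief factors and uses the classification of finite simple groups. Section \ref{Sfinite} assembles the proof, using Lazard's characterization of $\ell$-adic analytic groups.

Our proof does not list the CM curves in a given signature. It would be interesting to know whether the Klein quartic is the only CM Hurwitz curve. One may also ask whether the automorphism group of a CM curve with many automorphisms always has an abelian subgroup of absolutely bounded index.

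\section{Preliminaries}

Unless stated otherwise, curves are smooth, projective and connected over $\ol\Q\subset\C$. We count $\P^1$ as a CM curve. The $\ell$-adic valuation $v_\ell$ is normalized by $v_\ell(\ell)=1$.

\subsection{CM curves}\label{SCM}
A curve dominated by a CM curve has CM. Let $\X$ be a CM curve of genus $g\ge1$ with Jacobian $J$. Then $\End(J)\otimes\Q$ contains a product $E$ of CM fields, of dimension $2g$, on which the Rosati involution is complex conjugation $a\mapsto\ol a$. The $E$-module $H_1(\X,\Q)$ is free of rank one. The set $\Phi$ of characters $E\to\ol\Q$ occurring in $H^0(\X,\Omega^1)$ contains exactly one character from each conjugate pair. The variety $J$ has potentially good reduction everywhere \cite[Theorem 6]{ST}. By the Shimura--Taniyama formula, the reduction is ordinary above every prime that splits completely in $E$.

\subsection{Three-point covers}
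A \emph{three-point $G$-cover} is a Galois cover $t:\X\to\P^1$ with group $G$ which is unramified outside $\{0,1,\infty\}$. We allow any genus. If $\X$ has CM, then every quotient of $G$ is again the group of a CM three-point cover.

Let $d=d(\X,G)$ be the least positive degree of a $G$-invariant class in $\Pic(\X)$. Equivalently, $d$ is the order of the class of the torsor $\Pic^1(\X)$ in $H^1(G,J(\ol\Q))$. Let $M(G)=H^2(G,\ol\Q^\times)$ be the Schur multiplier. The following is standard; compare \cite[\S2]{Dolgachev}.

\begin{lem}\label{Ldegree}
Suppose that all ramification indices divide $e$. Then there is a common divisor $m$ of $|M(G)|$ and $2d$ such that $|G|$ divides $emd$. In particular, $|G|$ divides $2ed^2$.
\end{lem}

\begin{proof}
Let $L$ be an invariant class of degree $d$, and let $m$ be the order of the obstruction in $M(G)$ to linearizing $L$. Then $L^m$ can be linearized, so by Hilbert's Theorem 90 it is represented by an invariant divisor. The size of every $G$-orbit on $\X$ is an integer multiple of $|G|/e$, so $|G|$ divides $emd$.

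The spaces $H^i(\X,L^{\pm1})$ are projective representations of $G$ whose cocycle has order $m$. Taking determinants shows that $m$ divides their dimensions. Hence $m$ divides $\chi(L)-\chi(L^{-1})=2d$.
\end{proof}

\subsection{The weight of an $\ell$-group}
The \emph{weight} of a finite $\ell$-group $P$ is
\[
w(P)=\min\sum_{i=1}^{s}\Big(a_i+\frac1{\ell-1}\Big).
\]
The minimum is taken over all subnormal series $P=P_0\supset\dots\supset P_s=1$ in which $P_{i-1}/P_i$ is abelian of exponent $\ell^{a_i}$. Thus $w(1)=0$, and an elementary abelian group has weight at most $2$. For any finite group $G$, we write $w_\ell(G)$ for the weight of a Sylow $\ell$-subgroup.

\begin{lem}\label{Lweight}
Let $Q\subseteq P$ be finite $\ell$-groups.
\begin{enumerate}[\upshape (i)]
\item We have $w(Q)\le w(P)$, and $w(P)\le w(Q)+w(P/Q)$ if $Q$ is normal.
\item We have $w(P\times\dots\times P)=w(P)$ and $v_\ell(\exp P)\le w(P)\le2v_\ell(|P|)$.
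\item If $P$ embeds in $GL_n(\ol\F_\ell)$, or in $S_n$, then $w(P)\le2\lceil\log_2n\rceil$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (i) and (ii) follow from the definition. In (iii) we may assume $P\subseteq1+\mathfrak n$, where $\mathfrak n$ is the algebra of strictly upper triangular matrices. The filtration by the subgroups $1+\mathfrak n^{2^i}$ has elementary abelian quotients.
\end{proof}

\section{Invariant divisor classes on CM curves}\label{Skey}

Let $t:\X\to\P^1$ be a three-point $G$-cover. Fix a prime $\ell$ and an embedding $\iota:\ol\Q\to\ol\Q_\ell$. Extend the Gauss norm of $\ol\Q_\ell(t)$ to the function field $\ol\Q_\ell(\X)$, and let $I_\iota\subseteq G$ be the inertia group. It is well defined up to conjugacy, and it is an $\ell$-group because the value group is divisible. Write $\ol\iota$ for the composite of $\iota$ with complex conjugation on $\ol\Q$.

\begin{thm}\label{Tkey}
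If $\X$ has CM, then
\[
v_\ell(d(\X,G))\le\max\{w(I_\iota),w(I_{\ol\iota})\}+\frac1{\ell-1}.
\]
\end{thm}

In genus $0$ we have $d=1$, so we assume $g\ge1$ in the proof.

\subsection{Bounding derivatives}
The method of the next lemma goes back to Dwork and Robba \cite{DR}.

\begin{lem}\label{Lderivative}
For every extension of the Gauss norm and every $y\in\ol\Q_\ell(\X)$, we have $|dy/dt|\le|\ell|^{-w(I_\iota)}|y|$.
\end{lem}

\begin{proof}
Let $F_0$ be the completion of $\ol\Q_\ell(t)$. The derivation $\partial=d/dt$ extends to $F_0$ and to each finite extension $F/F_0$. The Taylor map
\[
\tau:F\to F[[z]],\qquad \tau(y)=\sum_n\partial^n(y)z^n/n!,
\]
is a ring homomorphism. Say that $F$ \emph{has radius $\rho$} if every $\tau(y)$ converges for $|z|<\rho$. If a subfield containing $F_0$ has radius $\rho$, it suffices to check this on generators over that subfield. When $F$ has radius $\rho$ and $y\neq0$, the series $\tau(y)$ has no zero in the disc, because $\tau(y)\tau(1/y)=1$. Its Newton polygon then gives
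\begin{equation}\label{Etaylor}
|\partial^n(y)/n!|\,\rho^n\le|y|\qquad(n\ge0).
\end{equation}

The map $\tau$ sends the ring of integers of $F_0$ to power series with integral coefficients. By Hensel's lemma the same holds for unramified extensions of $F_0$. So these fields have radius $1$.

Suppose $F$ has radius $\rho$, and let $F'/F$ be abelian of exponent $\ell^a$. Then $F'$ is generated by elements $y$ with $y^{\ell^a}=u\in F^\times$, and $\tau(y)=y\,(\tau(u)/u)^{1/\ell^a}$. By \eqref{Etaylor}, $|\tau(u)/u-1|\le|z|/\rho$ on the disc. The binomial series $(1+X)^{1/\ell^a}$ converges for $|X|<|\ell|^{a+1/(\ell-1)}$. So $F'$ has radius $\rho\,|\ell|^{a+1/(\ell-1)}$.

By induction along a subnormal series of $I_\iota$, the completion of $\ol\Q_\ell(\X)$ has radius $|\ell|^{w(I_\iota)}$. Now take $n=1$ in \eqref{Etaylor}.
\end{proof}

\subsection{Absolute differentials}
Assume that $\X$ has CM, and fix $c\in\ol\Q_\ell^\times$ with $v_\ell(c)>w(I_\iota)$. Let $\Sigma=t^{-1}\{0,1,\infty\}$, with its reduced structure. Choose a finite extension $K/\Q_\ell$, with ring of integers $R$ and uniformizer $\pi$, so large that the following hold.
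\begin{enumerate}[(a)]
\item The cover, the action of $G$ and a point $y_0\in\X$ are defined over $K$, and $J$ extends to an abelian scheme $\J/R$.
\item We have $c\in K$ and $v_\ell(c/\pi)\ge w(I_\iota)$.
\item The curve $\X$ has a regular semistable model $\Y/R$ with an action of $G$, and $t$ extends to a morphism $f:\Y\to\P^1_{\Z_\ell}$.
\end{enumerate}
For (c), take the minimal resolution of the stable model of the marked curve $(\X,\Sigma)$.

We identify $\Pic^1(\X)$ with $J$ by means of $y_0$. Then $G$ acts on $\J$ by affine automorphisms, whose linear parts give the usual action. The natural map $\X\to\Pic^1(\X)$ extends to an equivariant morphism $j:\Y\to\J$, because $\Y$ is regular \cite[\S8.4, Corollary 6]{BLR}. Put $\omega_\J=H^0(\J,\Omega^1_{\J/R})$.

The point of the next lemma is that $c$ does not depend on the ramification of $K$.

\begin{lem}\label{Llift}
There is a $G$-equivariant $R$-linear map $\omega_\J\to H^0(\J,\Omega^1_{\J/\Z_\ell})$, written $\omega\mapsto\tilde\omega$, such that $\tilde\omega$ has image $c\omega$ in $\omega_\J$.
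\end{lem}

\begin{proof}
Let $\LL=\Omega^1_{\P^1/\Z_\ell}(0+1+\infty)$. Let $D\subset\Y$ be the reduced divisor formed by the special fiber and the closure of $\Sigma$. On the generic fiber, $f^*\LL(-D)$ is $\Omega^1_\X$.

We claim that $c\,j^*\omega$ extends to a section of $f^*\LL(-D)$ on $\Y$. Locally on $\Y$, the form $j^*\omega$ is a sum of terms $a\,db$ with $a,b$ regular. So Lemma \ref{Lderivative} gives $|(c/\pi)\,j^*\omega/dt|\le1$ for every extension of the Gauss norm. These extensions correspond to the vertical prime divisors of the normalization $\Y_0$ of $\P^1_R$ in $K(\X)$. Hence $(c/\pi)j^*\omega$ is a regular section of the pullback of $\LL$ to $\Y_0$, and therefore of $f^*\LL$. It vanishes along $\Sigma$, and the claim follows.

Let $\Omega^{\log}$ be the sheaf of logarithmic differentials of $(\Y,D)$ over $\Z_\ell$. There are canonical $\OO_\Y$-linear maps
\[
f^*\LL(-D)\longrightarrow\OO_\Y(-D)\otimes\Omega^{\log}\longrightarrow\Omega^1_{\Y/\Z_\ell}.
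\]
The first is pullback. For the second, let $z_i$ be local equations of the components of $D$ and let $z=\prod z_i$. It sends $z\otimes da$ to $z\,da$ and $z\otimes\dlog z_i$ to $(z/z_i)\,dz_i$. This respects the relations $z_i\dlog z_i=dz_i$ and does not depend on the choice of the $z_i$.

Let $s(\omega)\in H^0(\Y,\Omega^1_{\Y/\Z_\ell})$ be the image of $c\,j^*\omega$. The map $s$ is $R$-linear and $G$-equivariant. The image of $s(\omega)$ in $\Omega^1_{\Y/R}$ is $c\,j^*\omega$, since this holds on the generic fiber and $\Omega^1_{\Y/R}$ is $R$-flat.

For $\mathcal Z=\J$ and for $\mathcal Z=\Y$, the sequence
\begin{equation}\label{Eabsolute}
0\to\OO_{\mathcal Z}\otimes_R\Omega^1_{R/\Z_\ell}\to\Omega^1_{\mathcal Z/\Z_\ell}\to\Omega^1_{\mathcal Z/R}\to0
\end{equation}
is exact. For $\Y$, the kernel of the first map is supported at the nodes, and it vanishes because $\OO_\Y/\pi^n$ has no embedded points.

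By \cite[\S9.7]{BLR} we have $\Pic^0_{\Y/R}=\J$. So $j^*:\Pic^0_{\J/R}\to\Pic^0_{\Y/R}$ is a homomorphism of abelian schemes which is generically an isomorphism, hence an isomorphism. On Lie algebras this gives $H^1(\J,\OO)\cong H^1(\Y,\OO)$. The cohomology of $\OO$ is $R$-free for both schemes, so $j^*$ induces isomorphisms on $H^0$ and $H^1$ of the left-hand terms of \eqref{Eabsolute}.

A diagram chase now gives a unique lift $\tilde\omega$ of $c\omega$ with $j^*\tilde\omega=s(\omega)$. Linearity and equivariance follow from uniqueness.
\end{proof}

\subsection{Using complex multiplication}
Let $T=T_\ell J(\ol\Q)$. We write its elements as $x=(x_n)$ with $x_n\in J[\ell^n]$. Fix a compatible system of primitive $\ell^n$-th roots of unity $\zeta_n\in\ol\Q$. The Weil pairings $e_n$ then give a perfect $G$-invariant pairing $\<\ ,\ \>:T\times T\to\Z_\ell$.

Let $\C_\ell$ be the completion of $\ol\Q_\ell$. We have $T\otimes\C_\ell=V_\iota\oplus V_{\ol\iota}$, where $V_\iota$ is the sum of the eigenlines of $E$ for the characters in $\iota\circ\Phi$. Write $x=x_\iota+x_{\ol\iota}$ accordingly.

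Let $\ol\Z_\ell$ be the ring of integers of $\ol\Q_\ell$, and put $\Omega=\Omega^1_{\ol\Z_\ell/\Z_\ell}$. By Fontaine's theorem \cite[\S1]{Fontaine}, the rule $a\dlog\iota(\zeta_n)\mapsto a/\ell^n$ defines an isomorphism
\begin{equation}\label{Efontaine}
\Omega\cong\ol\Q_\ell/\mathfrak a,\qquad\mathfrak a=\{a\in\ol\Q_\ell: v_\ell(a)\ge-1/(\ell-1)\}.
\end{equation}
In particular, $T_\ell\Omega$ is the closure $\hat{\mathfrak a}$ of $\mathfrak a$ in $\C_\ell$. We identify $\ol\Q_\ell/\mathfrak a$ with $\C_\ell/\hat{\mathfrak a}$.

\begin{lem}\label{Lperiod}
There is a $G$-equivariant homomorphism $\Psi_\iota:\Pic(\X)\to\Hom_{\Z_\ell}(T,\ol\Q_\ell/\mathfrak a)$ such that
\[
\Psi_\iota(x_n)(y)=c\,\ell^{-n}\<x_\iota,y\>\qquad\text{for all }x,y\in T,\ n\ge0 .
\]
\end{lem}

\begin{proof}
For $y\in T$, let $\eta_y\in\omega_\J\otimes_R\OO_{\C_\ell}$ be the pullback of the invariant differential of $\mu_{\ell^\infty}$ under the homomorphism $\J[\ell^\infty]\to\mu_{\ell^\infty}$ given by the pairings $e_n(\cdot,y_n)$. A class $u\in\Pic^1(\X)$ gives a point of $\J(\ol\Z_\ell)$, and so a map $\omega\mapsto u^*\tilde\omega$ from $\omega_\J$ to $\Omega$. Extend this map $\OO_{\C_\ell}$-linearly, and let $\Psi_\iota(u)(y)$ be its value at $\eta_y$. For $\gamma\in G$ we have $\gamma^*\eta_{\gamma y}=\eta_y$, so $\Psi_\iota$ is equivariant on $\Pic^1(\X)$.

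Let $\mu$ be the group law of $\J$. The form $\mu^*\tilde\omega-\mathrm{pr}_1^*\tilde\omega-\mathrm{pr}_2^*\tilde\omega$ on $\J\times_R\J$ has zero image in the relative differentials. It is therefore a constant in $\Omega^1_{R/\Z_\ell}$. So $\Psi_\iota$ is an affine map on $\Pic^1(\X)$, and it extends uniquely to an equivariant homomorphism on $\Pic(\X)$.

Define a bilinear form $b:T\times T\to\C_\ell$ by $c\,b(x,y)=(\Psi_\iota(x_n)(y))_n\in T_\ell\Omega$. The map $T_\ell\Omega\to T_\ell\Omega^1_{\ol\Z_\ell/R}$ is injective, because $\Omega^1_{R/\Z_\ell}$ is finite. The image of $\Psi_\iota(x_n)(y)$ in $\Omega^1_{\ol\Z_\ell/R}$ is $c\,x_n^*\eta_y$. Thus $b(x,y)$ is Fontaine's integral $\int_x\eta_y$, where $\int_x\omega=(x_n^*\omega)_n$. Extend $b$ bilinearly to $T\otimes\C_\ell$. It remains to show that $b(x,y)=\<x_\iota,y\>$.

For $a\in E\cap\End(J)$ we have $\int_{ax}\omega=\int_xa^*\omega$ and $a^*\eta_y=\eta_{\ol ay}$. The first identity shows that $b(x,y)=0$ for $x\in V_{\ol\iota}$, since the characters in $\ol\iota\circ\Phi$ do not occur in $\omega_\J\otimes\C_\ell$. The two together give $b(ax,y)=b(x,\ol ay)$. So $b$, like $\<\ ,\ \>$, vanishes on $V_\iota\times V_\iota$.

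Finally, pull back the invariant differential of $\mu_{\ell^n}$ along $e_n:\J[\ell^n]\times_R\J[\ell^n]\to\mu_{\ell^n}$, and then along the point $(x_n,y_n)$. Separating the contributions of the two factors gives
\[
\dlog e_n(x_n,y_n)=x_n^*\eta_y-y_n^*\eta_x\quad\text{in }\Omega^1_{\ol\Z_\ell/R};
\]
compare \cite{Fontaine}. Hence $b(x,y)-b(y,x)=\<x,y\>$. For $x\in V_\iota$ and $y\in V_{\ol\iota}$ this reads $b(x,y)=\<x,y\>$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tkey}]
Let $w=\max\{w(I_\iota),w(I_{\ol\iota})\}$ and $k=\lfloor w+1/(\ell-1)\rfloor$. Choose $c$ with $v_\ell(c)>w$ and $\lfloor v_\ell(c)+1/(\ell-1)\rfloor=k$. Apply Lemma \ref{Lperiod} to both $\iota$ and $\ol\iota$, with the same $c$. We obtain an equivariant homomorphism
\[
c^{-1}(\Psi_\iota+\Psi_{\ol\iota}):\Pic(\X)\to\Hom_{\Z_\ell}(T,\ol\Q_\ell/c^{-1}\mathfrak a)
\]
which sends $x_n$ to $\ell^{-n}\<x,\cdot\>$.

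We have $\Q_\ell\cap c^{-1}\mathfrak a=\ell^{-k}\Z_\ell$. Since $\Q_\ell/\Z_\ell$ is an injective $\Z_\ell$-module, the map $\ell^k:\Q_\ell/\ell^{-k}\Z_\ell\to\Q_\ell/\Z_\ell$ extends to $\ol\Q_\ell/c^{-1}\mathfrak a$. Compose with such an extension, and identify $\Hom_{\Z_\ell}(T,\Q_\ell/\Z_\ell)$ with $J[\ell^\infty]$ by the Weil pairing. The result is an equivariant homomorphism
\[
r:\Pic(\X)\to J[\ell^\infty]
\]
whose restriction to $J[\ell^\infty]$ is multiplication by $\ell^k$.

The group $J(\ol\Q)/J_{\mathrm{tors}}$ is uniquely divisible, so $H^1(G,J(\ol\Q))=H^1(G,J_{\mathrm{tors}})$. The $\ell$-primary part of this group is $H^1(G,J[\ell^\infty])$. The class of $\Pic^1(\X)$ vanishes in $H^1(G,\Pic(\X))$. Applying $r$, we see that $\ell^k$ kills its $\ell$-primary component. Hence $v_\ell(d)\le k$.
\end{proof}

\subsection{Consequences for Sylow subgroups}

\begin{cor}\label{Csylow}
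Let $G$ be the group of a CM three-point cover whose ramification indices divide $e$, and let $\ell$ be a prime.
\begin{enumerate}[\upshape (i)]
\item We have $v_\ell(|G|)\le2w_\ell(G)+v_\ell(2e)+2$.
\item If $\ell\nmid e\,|M(G)|$, then a Sylow $\ell$-subgroup of $G$ is cyclic or has order at least $\ell^{\ell-1}$.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem \ref{Tkey} gives $v_\ell(d)\le w_\ell(G)+1/(\ell-1)$. With Lemma \ref{Ldegree} this proves (i). In (ii), put $v=v_\ell(|G|)$, so that $v\le v_\ell(d)$ by the same lemma. A non-cyclic group of order $\ell^v$ has a subnormal series with at most $v-1$ factors, all elementary abelian. Hence $v(\ell-1)\le(v-1)\ell+1$, that is, $v\ge\ell-1$.
\end{proof}

\begin{cor}\label{Calt}
If $\X$ is a CM curve with many automorphisms, then $\Aut(\X)$ has no quotient isomorphic to $A_n$ or $S_n$ with $n\ge15$.
\end{cor}

\begin{proof}
Consider the CM three-point cover attached to such a quotient. There is a prime $\ell\ge5$ with $3\ell\le n<\ell^2$: take $5$ or $7$ if $n\le48$, and use Bertrand's postulate otherwise. The Sylow $\ell$-subgroups are elementary abelian of rank at least $3$, and the Schur multiplier has order $2$. No ramification index is divisible by $\ell^2$, so Lemma \ref{Ldegree} gives $v_\ell(d)\ge2$. But Theorem \ref{Tkey} gives $v_\ell(d)\le1+2/(\ell-1)<2$.
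\end{proof}

\section{Abelian covers}\label{Sabelian}

In this section we prove the following.

\begin{prop}\label{Pabelian}
Let $X$ be a curve of genus at least $1$, let $\Sigma\subset X$ be finite, and let $e\ge1$. Consider the abelian covers of $X$ which are unramified outside $\Sigma$ and have ramification indices dividing $e$. Only finitely many of them are CM curves of genus at least $2$.
\end{prop}

\subsection{An obstruction modulo $p^2$}
Let $p$ be an odd prime, $k=\ol\F_p$ and $W=W(k)$, with Frobenius automorphism $\sigma$. Let $Z$ be the special fiber of a smooth proper curve over $W$, and let $F:Z\to Z'$ be the relative Frobenius. Put $\B=F_*\OO_Z/\OO_{Z'}$. The differential and the Cartier operator give an exact sequence
\begin{equation}\label{Ecartier}
0\to\B\to F_*\Omega^1_Z\to\Omega^1_{Z'}\to0 .
\end{equation}

We recall the construction of Deligne and Illusie \cite[\S2]{DI}. Choose local lifts $F_i$ of $F$ over $W$. Then $(F_j^*-F_i^*)/p\equiv\xi_{ij}\circ d\pmod p$ for a cocycle of maps $\xi_{ij}:\Omega^1_{Z'}\to F_*\OO_Z$. This defines a class $\xi\in\mathrm{Ext}^1(\Omega^1_{Z'},F_*\OO_Z)$, which is compatible with \'etale pullback. The maps $F_i^*/p$ are local splittings of \eqref{Ecartier}, with differences $d\circ\xi_{ij}$. So $\xi$ lifts the class of the extension \eqref{Ecartier}, up to sign.

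For $L\in\Pic^0(Z')$, the inclusion $\OO_{Z'}\subset F_*\OO_Z$ and the class $\xi$ induce maps
\[
h_L:H^1(Z',L)\to H^1(Z,F^*L),\qquad\xi_L:H^0(Z',\Omega^1\otimes L)\to H^1(Z,F^*L).
\]

\begin{lem}\label{LCMmodp}
Suppose that the curve over $W$ comes from a CM curve over a number field $K$, with good reduction at a place $v$ that is unramified over $p$. Then the images of $h_\OO$ and $\xi_\OO$ meet only in $0$.
\end{lem}

\begin{proof}
Let $J$ and $E$ be as in \S\ref{SCM}, and put $O=E\cap\End(J)$. After an extension unramified at $v$, we may assume that $O$ acts over $K$. Let $H$ be the first de Rham cohomology over $W$, and let $H'=H\otimes_{W,\sigma}W$. Both are $O\otimes W$-modules. We first show that $\Fil^1H=\varepsilon H$ for an idempotent $\varepsilon\in O\otimes W$.

Let $p^f$ be the size of the residue field at $v$, and let $u\in K_v$ be a root of unity of order $p^f-1$. Let $\psi(u)\in E\otimes\Q_p$ be the determinant of $u$ acting on the $E\otimes\Q_p$-module $\Lie(J_{K_v})$. By the main theorem of complex multiplication \cite[\S7, Theorem 11 and its corollaries]{ST}, some element of the inertia group at $v$ acts on $T_pJ$ as $\psi(u)$. So $\psi(u)$ preserves $T_pJ$, and therefore $\psi(u)\in O\otimes\Z_p$.

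For a character $\tau:E\to\ol\Q_p$ we have
\[
\tau(\psi(u))=u^{a_0+a_1p+\dots+a_{f-1}p^{f-1}},
\]
where $a_i\in\{0,1\}$ is the multiplicity of $\tau$ in $\Lie(J_{K_v})\otimes_{K_v,\sigma^i}\ol\Q_p$. As $p$ is odd, the exponent is less than $p^f-1$. So $\tau(\psi(u))$ determines $a_0$, which records whether $\tau$ occurs in $\Fil^1H$. Since $\psi(u)$ has order prime to $p$, its spectral projectors lie in $O\otimes W$. A suitable sum of them is the required $\varepsilon$.

Put $\varepsilon'=(1\otimes\sigma)(\varepsilon)$, so that $\Fil^1H'=\varepsilon'H'$. The crystalline Frobenius $\varphi:H'\to H$ is $O\otimes W$-linear. Modulo $pH+\Fil^1H$, the map $\varphi$ induces $h_\OO$ on $H'/\Fil^1H'$, and $\varphi/p$ induces $\pm\xi_\OO$ on $\Fil^1H'$. Indeed, for a global form $\omega$ the class $\varphi(\omega)$ is represented by the \v Cech cocycle $(F_i^*\omega,\int_{F_i}^{F_j}\omega)$, and Taylor's formula gives $\int_{F_i}^{F_j}\omega\equiv p\,\xi_{ij}(\omega)\pmod{p^2}$; see also \cite[\S5.2]{HW}.

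Thus $\varepsilon'$ acts as $0$ on the image of $h_\OO$ and as $1$ on the image of $\xi_\OO$.
\end{proof}

\subsection{Using the theta divisor}
Suppose now that $Z$ is ordinary of genus $g\ge2$. By Raynaud \cite{Raynaud}, the determinant of the cohomology of $\B\otimes L$ defines an effective divisor $\Theta\subset\Pic^0(Z')$. It is algebraically equivalent to $(p-1)\theta$, where $\theta$ is the usual theta divisor. We have $L\notin\Theta$ if and only if $H^1(\B\otimes L)=0$, and in that case $h_L$ is an isomorphism. Since $Z$ is ordinary, $0\notin\Theta$, and the isogeny $F^*:\Pic^0(Z')\to\Pic^0(Z)$ is \'etale.

Let $U\subset\Pic^0(Z')$ be the complement of $\ker F^*$. Over $U$, the maps $\xi_L$ form a morphism of vector bundles.

\begin{lem}\label{Lnonvanishing}
Let $B\subseteq\Pic^0(Z')$ be a non-zero abelian subvariety. Then $\xi_L\ne0$ for general $L\in B$.
\end{lem}

\begin{proof}
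Suppose not, so that $\xi_L=0$ on $B\cap U$. The sequence \eqref{Ecartier} gives an exact sequence
\begin{equation}\label{Elong}
H^0(\Omega^1_{Z'}\otimes L)\to H^1(\B\otimes L)\to H^1(F_*\Omega^1_Z\otimes L),
\end{equation}
whose first map factors through $\xi_L$. For $L\in U$ the last term is zero. So $\Theta\cap B$ lies in the finite set $B\cap\ker F^*\subseteq B[p]$. Since $\Theta$ is ample, $B$ is an elliptic curve, and $\Theta\cap B$ has at most $p-1$ points.

Put $n=\theta\cdot B$, so that $\Theta\cdot B=(p-1)n$. The number $n$ is the degree of the map $Z'\to B^\vee$ dual to the inclusion of $B$, so $n\ge2$.

Let $L_0\in\Theta\cap B$ and $R=\OO_{B,L_0}$, and let $\LL$ be the Poincar\'e bundle on $Z'_R$. Consider the $R$-modules
\[
M_0=H^1(F_*\OO_Z\otimes\LL)_{\mathrm{tors}},\qquad M=H^1(\B\otimes\LL),\qquad M_1=H^1(F_*\Omega_Z^1\otimes\LL).
\]
The length of $M$ is the intersection multiplicity of $\Theta$ and $B$ at $L_0$. Since $F^*$ is \'etale, $F^*\LL$ is a deformation of $\OO_Z$ which is non-trivial to first order. Its cohomology is therefore computed by a map $R\to R^g$ whose entries generate the maximal ideal. So $M_0$ has length $1$. By Serre duality and the same argument for $\LL^{-1}$, so does $M_1$.

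The map $\xi_\LL$ vanishes generically, so its image lies in $M_0$. By \eqref{Elong} over $R$, the kernel of $M\to M_1$ lies in the image of $M_0\to M$. Hence $M$ has length at most $2$. This gives $(p-1)n\le2(p-1)$, so $n=2$.

Now the involution of the double cover $Z'\to B^\vee$ acts compatibly on $M_0$, $M$ and $M_1$. As $p$ is odd, the invariant parts are the analogous modules for the elliptic curve $B^\vee$. Those of $M_0$ and $M_1$ are non-zero, because $F^*L_0$ is trivial. So the involution acts trivially on $M_0$ and $M_1$, and hence on $M$. On $B^\vee$ the bundle $\LL$ has no cohomology, since $L_0\ne0$. So the invariant parts of $M$ and $M_0$ are isomorphic. Thus $M$ has length $1$ for every $L_0$, and $2(p-1)\le p-1$, which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pabelian}]
For a character $\chi$ of $\pi_1(X\setminus\Sigma)$ of finite order, let $X_\chi\to X$ be the corresponding cyclic cover. Suppose the proposition is false. Then there are distinct characters $\chi_1,\chi_2,\dots$, with ramification orders dividing $e$, such that each $X_{\chi_i}$ is a CM curve of genus at least $2$. If $g(X)=1$, we use here that the character group of a ramified abelian cover is generated by its ramified characters.

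We may assume that each sufficiently large prime divides the order of at most one $\chi_i$. This is clear if only finitely many primes divide the orders. Otherwise, pass to a subsequence and choose distinct primes $\ell_i$ dividing the order of $\chi_i$. Then replace $\chi_i$ by the product of its primary components at the primes dividing $e\ell_i$. This is a power of $\chi_i$ with the same ramification.

If $g(X)\ge2$, replace each $\chi_i$ by $\chi_i^e$, discard repetitions, and put $\chi_0=1$. If $g(X)=1$, pass to a subsequence on which the restrictions to the inertia groups are constant, and let $\chi_0$ be one of its members. In both cases $\chi_i=\chi_0\psi_i$ with infinitely many distinct unramified $\psi_i$, and $X_{\chi_0}$ is a CM curve of genus at least $2$.

Choose a large prime $p$ which splits completely in the CM algebra of $X_{\chi_0}$, and discard the $\chi_i$ whose order is divisible by $p$. By the theory of tame covers, all remaining covers have good reduction over number fields, at places unramified over $p$. So Lemma \ref{LCMmodp} applies to each $X_{\chi_i}$. Let $Z$ be the reduction of $X_{\chi_0}$; it is ordinary. Let $X'$ be the Frobenius twist of the reduction of $X$. The $\psi_i$ correspond to distinct line bundles $L_i\in\Pic^0(X')$ of order prime to $p$. We use the same names for their pullbacks to $Z'$.

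The maps $h_\OO$ and $\xi_\OO$ for $X_{\chi_i}$ respect the decomposition into eigenspaces. Pull back to $X_{\chi_0}\times_XX_{\psi_i}$, which is \'etale over $X_{\chi_0}$. This identifies their $\chi_i^j$-components with the $\chi_0^j$-components of the maps $h_L$ and $\xi_L$ for $Z$, where $L=L_i^j$. So Lemma \ref{LCMmodp} gives, for all $i$ and $j$:
\begin{equation}\label{Evanish}
\text{if $L=L_i^j\notin\Theta$, then the $\chi_0^j$-component of $\xi_L$ is zero.}
\end{equation}

Suppose $g(X)=1$. For each $j\ge1$ the points $L_i^j$ are dense in $\Pic^0(X')$. Let $B$ be the image of $\Pic^0(X')$ in $\Pic^0(Z')$. It is not contained in $\Theta$, as $0\notin\Theta$. By \eqref{Evanish}, every component of $\xi_L$ vanishes for general $L\in B$. This contradicts Lemma \ref{Lnonvanishing}.

Suppose $g(X)\ge2$, so that $Z'=X'$. Let $S$ be the Zariski closure of the set of all $L_i^j$. It has positive dimension and is stable under multiplication by every integer. So some component $S_1$ of maximal dimension satisfies $[2^a]S_1=S_1$ for some $a\ge1$. Such a subvariety is a translate of an abelian subvariety $B$, as one sees by dividing by its stabilizer and comparing the degrees of $S_1$ and $[2^a]^{-1}S_1$. All $k$-points are torsion, so a multiple of $S_1$ equals $B$, and $B\subseteq S$. By \eqref{Evanish}, $\xi_L$ vanishes on $S\cap(U\setminus\Theta)$, which contains a dense open subset of $B$. This again contradicts Lemma \ref{Lnonvanishing}.
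\end{proof}

\section{Non-abelian chief factors}\label{Ssimple}

Fix $e\ge1$. Call a finite group \emph{admissible} if it is the group of a CM three-point cover whose ramification indices divide $e$. Quotients of admissible groups are admissible.

Corollary \ref{Csylow} does not exclude the groups in the next lemma. For them we use the inertia groups in Theorem \ref{Tkey}.

\begin{lem}\label{LPSL}
For all sufficiently large primes $p$, neither $PSL_2(\F_p)$ nor $PGL_2(\F_p)$ is admissible.
\end{lem}

\begin{proof}
Put $N=2e$. Let $A/\Q(t)$ be the Jacobian of the curve
\[
y_0^N=x,\qquad y_1^N=x-1,\qquad y_2^N=x-t .
\]
We use the classical description of Euler's hypergeometric integrals; see \cite{DM}. Let $\alpha,\beta,\gamma$ be $N$-th roots of unity with $\alpha,\beta,\gamma,\alpha\beta\gamma\ne1$. Then $H^1(A)$ has an eigenspace which is a local system of rank two on $\P^1\setminus\{0,1,\infty\}$, with local monodromy eigenvalues
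\[
\{1,\alpha\gamma\},\qquad\{1,\beta\gamma\},\qquad\{\gamma^{-1},(\alpha\beta\gamma)^{-1}\}.
\]

Let $p\ge5$ with $p\nmid N$. Let $\X\to\P^1$ be a CM three-point cover with group $G$ equal to $PSL_2(\F_p)$ or $PGL_2(\F_p)$, and with ramification indices dividing $e$. Lift the local monodromies to $g_0,g_1,g_\infty\in GL_2(\ol\F_p)$, with product $1$ and with eigenvalues $\{1,u\}$, $\{1,v\}$ and $\{z_1,z_2\}$. Then $u$, $v$, $z_1z_2$ and $z_1/z_2$ are $e$-th roots of unity, so all the eigenvalues are $N$-th roots of unity.

The lifted representation is irreducible. So no product of three eigenvalues, one from each matrix, equals $1$. We may therefore take for $(\alpha,\beta,\gamma)$ the Teichm\"uller lifts of $(uz_1,vz_1,z_1^{-1})$. A two-dimensional semisimple representation of the free group on $g_0,g_1$ is determined by the characteristic polynomials of $g_0$, $g_1$ and $g_0g_1$. Hence ours is a subquotient of $H^1(A,\ol\F_p)$, and
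\[
\ol\Q(\X)\subseteq\ol\Q(t)(A[p]).
\]

Let $\ell\ne p$. Let $I$ be the inertia group, in the absolute Galois group of $\ol\Q(t)$, of an $\ell$-adic Gauss norm. It is a pro-$\ell$ group, contained in the inertia group of a discrete valuation of $\Q(t)$. By Raynaud's criterion for semistability \cite[Expos\'e IX, 3.5 and 4.7]{SGA7}, the subgroup of $I$ acting trivially on $A[15]$ acts unipotently on $A[p]$. Being pro-$\ell$, it acts trivially on $A[p]$.

So for every $\iota$, the order of $I_\iota$ divides $m=|\Aut(A[15])|$, where $A[15]$ is regarded as an abstract group. This number depends only on $e$. By Theorem \ref{Tkey} and Lemma \ref{Lweight}(ii), the prime-to-$p$ part of $d$ divides $2m^2$. By Lemma \ref{Ldegree}, $(p^2-1)/2$ divides $8em^4$.
\end{proof}

\begin{prop}\label{Psimple}
There are only finitely many admissible groups whose only minimal normal subgroup is non-abelian.
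\end{prop}

\begin{proof}
Such a group satisfies $S^k\subseteq G\subseteq\Aut(S)\wr S_k$, with $S$ non-abelian simple. We use the classification of finite simple groups, together with the known orders, outer automorphism groups and Schur multipliers \cite{GLS}. Let $\ell$ be the defining characteristic if $S$ is of Lie type, and let $\ell=2$ otherwise. Put $u=v_\ell(|S|)\ge1$.

The group $S$ embeds in $GL_n(\ol\F_\ell)$ with $n=O(u)$. One takes the adjoint representation for groups of Lie type and the permutation representation for alternating groups. Moreover, the $\ell$-part of $|\Out(S)|$ is $O(u)$. By Lemma \ref{Lweight},
\[
w_\ell(G)\le w_\ell(S)+w_\ell(\Out(S))+w_\ell(S_k)=O(\log(2uk)),
\]
with absolute implied constants. Since $v_\ell(|G|)\ge uk$, Corollary \ref{Csylow}(i) bounds $uk$ in terms of $e$.

So apart from finitely many $G$, the group $S$ is of Lie type, of bounded rank, over a field of bounded degree over $\F_\ell$, with $\ell$ as large as we wish. Then $[G:S^k]$ and $|M(S)|$ are bounded, and we may assume that $\ell$ divides neither of them, nor $e$. The $\ell$-part of $M(G)$ injects into $M(S^k)=M(S)^k$, so it is trivial.

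We may also assume $uk<\ell-1$. By Corollary \ref{Csylow}(ii), the Sylow $\ell$-subgroups of $G$ are cyclic. This forces $k=1$ and $S=PSL_2(\F_\ell)$, and Lemma \ref{LPSL} finishes the proof.
\end{proof}

\section{Finiteness results}\label{Sfinite}

Keep $e$ fixed, and let $\Delta=\<x,y\mid x^e=y^e=(xy)^e=1\>$. The three-point covers with ramification indices dividing $e$ correspond to the normal subgroups $N\subseteq\Delta$ of finite index. Write $\X_N$ for the curve attached to $N$. Let $\mathcal S$ be the set of those $N$ for which $\X_N$ is a CM curve of genus at least $2$. Since $\Delta$ is finitely generated, it has finitely many subgroups of each index.

Suppose $\X_N$ has CM and $V$ is a non-abelian chief factor of $\Delta/N$. Let $C$ be the centralizer of $V$ in $\Delta$. Then $\Delta/C$ is admissible, and its only minimal normal subgroup is isomorphic to $V$. By Proposition \ref{Psimple}, the subgroups $C$ arising in this way form a finite set $\mathcal K$.

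We show that $\mathcal S$ has finite branching, finitely many maximal elements, and no infinite descending chain.

\subsection{Minimal extensions}

\begin{lem}\label{Lbranching}
For each $N\in\mathcal S$, there are only finitely many $N'\in\mathcal S$ such that $N'\subset N$ and $N/N'$ is a minimal normal subgroup of $\Delta/N'$.
\end{lem}

\begin{proof}
If $N/N'$ is non-abelian, then $N'=N\cap C$ with $C\in\mathcal K$. For abelian $N/N'$, apply Proposition \ref{Pabelian} to $\X_N$.
\end{proof}

\begin{lem}\label{Lmaximal}
The set $\mathcal S$ has only finitely many maximal elements.
\end{lem}

\begin{proof}
Let $N$ be maximal, let $G=\Delta/N$, and let $V=M/N$ be a minimal normal subgroup of $G$. Then $\X_M$ has genus at most $1$, so $\X_N\to\X_M$ is ramified. Thus $V$ is either non-abelian or an elementary abelian $\ell$-group with $\ell\mid e$. In both cases $M$ determines $N$ up to finitely many choices. If $\X_M$ has genus $0$, then $[\Delta:M]\le\max\{60,2e\}$. So we may assume that $\X_M$ has genus $1$.

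Let $\Gamma/M$ be the subgroup of translations in $\Delta/M$. We have $[\Delta:\Gamma]\le6$, so there are finitely many possible $\Gamma$. Put $H=\Gamma/N$. Then $H/V$ is abelian, and the stabilizers in $H$ of points of $\X_N$ lie in $V$. If a normal subgroup $V_1$ of $G$ lies in $H$ and meets $V$ trivially, then $\X_N/V_1\to\X_\Gamma$ is ramified, so $\X_N/V_1$ has genus at least $2$. By the maximality of $N$:
\begin{equation}\label{Emonolith}
\text{every non-trivial normal subgroup of $G$ lying in $H$ contains $V$.}
\end{equation}

If $V$ is non-abelian, then \eqref{Emonolith} gives $C_H(V)=1$. So $N=\Gamma\cap C$ with $C\in\mathcal K$, which leaves finitely many choices.

Now let $V$ be an abelian $\ell$-group, and put $P=C_H(V)$. This group is nilpotent, so it is an $\ell$-group by \eqref{Emonolith}. The abelian group $H/P$ has order prime to $\ell$, because $G$ acts irreducibly on $V$. So $H=P\rtimes Q$ with $\ell\nmid|Q|$.

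Suppose $Q\ne1$. Then $C_V(Q)=V\cap Z(H)$ is trivial, so $Z(H)=1$ by \eqref{Emonolith}. Since $Q$ acts trivially on $P/V$, we have $P=V\times C_P(Q)$. The factor $C_P(Q)\cong P/V$ is abelian and commutes with $V$ and $Q$. So it is central in $H$, and hence trivial. Thus $P=V$, and $w_\ell(G)$ is bounded. Corollary \ref{Csylow}(i) bounds $|V|$. As $Q$ acts faithfully on $V$, the order of $G$ is bounded.

Suppose $Q=1$. Then $[H,H]\subseteq V$ is central in $H$ and killed by $\ell$. So $H/Z(H)$ is an elementary abelian $\ell$-quotient of $\Gamma$, and there are finitely many of these. Hence the genus one curve $\X_N/Z(H)$ is one of finitely many covers of $\P^1$. Apply Proposition \ref{Pabelian} to each of them.
\end{proof}

\subsection{Infinite towers}

\begin{lem}\label{Ltower}
The set $\mathcal S$ contains no infinite chain $N_1\supsetneq N_2\supsetneq\cdots$.
\end{lem}

\begin{proof}
Suppose it does, and let $\G=\varprojlim\Delta/N_i$. This is an infinite, finitely generated profinite group whose finite continuous quotients are all admissible. Let $\G_0$ be the closure of the image of $N_1\cap\bigcap_{C\in\mathcal K}C$. It is open and normal. By Proposition \ref{Pabelian},
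\begin{equation}\label{Efab}
\text{every open normal subgroup of $\G$ lying in $\G_0$ has finite abelianization.}
\end{equation}

We first reduce to a pro-$\ell$ group. Let $G$ be a finite quotient of $\G$, and let $G_0$ be the image of $\G_0$. Since $G_0$ centralizes every non-abelian chief factor of $G$, it is solvable. Let $\ol G$ be the quotient of $G$ by the core of a maximal subgroup. If $G_0$ has non-trivial image in $\ol G$, then $\ol G$ is a primitive permutation group with an abelian minimal normal subgroup. So
\[
\F_\ell^{\,r}\subseteq\ol G\subseteq\F_\ell^{\,r}\rtimes GL_r(\F_\ell)\subseteq GL_{r+1}(\F_\ell)
\]
for some $\ell$ and $r$. Corollary \ref{Csylow}(i) and Lemma \ref{Lweight}(iii) give
\[
r\le4\lceil\log_2(r+1)\rceil+v_\ell(2e)+2,
\]
so $r$ is bounded in terms of $e$.

By a theorem of Zassenhaus, the derived length of a solvable linear group is bounded in terms of its degree \cite[Chapter 3]{Wehrfritz}. So there is an $s$, independent of $G$, such that the $s$-th derived subgroup $G_0^{(s)}$ lies in every maximal subgroup of $G$. The Frattini subgroup of $G$ is nilpotent, so $G_0^{(s)}$ is nilpotent.

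Therefore the closed derived subgroup $\G_0^{(s)}$ is pronilpotent. By \eqref{Efab} it is open and has finite abelianization. So it has only finitely many non-trivial Sylow subgroups, and one of them is infinite. We divide $\G$ by the others. Now $\G$ has an infinite, finitely generated, open normal pro-$\ell$ subgroup $P$, and \eqref{Efab} holds with $P$ in place of $\G_0$.

Next we show that $P$ is $\ell$-adic analytic. Let $P=D_1\supseteq D_2\supseteq\cdots$ be the dimension subgroups of $P$ over $\F_\ell$. They are open and characteristic, and each $D_i/D_{2i}$ is elementary abelian. Hence $w_\ell(\G/D_n)=O(\log n)$, and Corollary \ref{Csylow}(i) gives $v_\ell([P:D_n])=O(\log n)$. So $D_n=D_{n+1}$ for some $n$. By Lazard's criterion \cite[Theorem 11.4]{DDMS}, $P$ has finite rank. It therefore has an open characteristic uniform subgroup $U$, of some dimension $r\ge1$ \cite[Chapter 4]{DDMS}.

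Put $U_n=U^{\ell^n}$. Then $[U:U_n]=\ell^{rn}$, the group $U/U_1$ is elementary abelian, and $U_i/U_{2i}$ is abelian of exponent $\ell^i$. For $n=2^a$, the series $U\supset U_1\supset U_2\supset U_4\supset\dots\supset U_n$ shows that $w(U/U_n)\le n+a+1$. Corollary \ref{Csylow}(i), applied to $\G/U_n$, gives
\[
rn\le2n+O(\log n).
\]
So $r\le2$. A Lie algebra of dimension $1$ or $2$ is not perfect, so $U$ has infinite abelianization. This contradicts \eqref{Efab}.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{Tmain}
For every $e\ge1$, only finitely many three-point Galois covers $\X\to\P^1$ with ramification indices dividing $e$ are CM curves of genus at least $2$. In particular, in each signature there are only finitely many CM curves with many automorphisms, and only finitely many Hurwitz curves have CM.
\end{thm}

\begin{proof}
A normal subgroup of $\Delta$ lying between two members of $\mathcal S$ belongs to $\mathcal S$. So every member of $\mathcal S$ is reached from a maximal one by finitely many steps $N\supset N'$ as in Lemma \ref{Lbranching}. If $\mathcal S$ were infinite, then Lemmas \ref{Lbranching} and \ref{Lmaximal}, together with K\"onig's lemma, would give an infinite descending chain. This contradicts Lemma \ref{Ltower}.
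\end{proof}

\begin{cor}\label{Cmain}
For every $\epsilon>0$, there are only finitely many complex CM curves $\X$, of any genus $g\ge2$, with
\[
|\Aut(\X)|\ge(12+\epsilon)(g-1).
\]
There are infinitely many with $|\Aut(\X)|>12(g-1)$.
\end{cor}

\begin{proof}
Let $\X/\Aut(\X)$ have genus $h$, with ramification indices $e_1\le\dots\le e_r$. The Riemann--Hurwitz formula gives
\[
0<2h-2+\sum_i\Big(1-\frac1{e_i}\Big)\le\frac2{12+\epsilon}<\frac16 .
\]
This forces $h=0$ and $r=3$. Positivity then gives $1/e_1+1/e_2\le5/6$, so $1/e_3\ge1/6-2/(12+\epsilon)$. Only finitely many signatures remain. Three-point covers are defined over $\ol\Q$, so Theorem \ref{Tmain} applies.

For $n\ge4$, the Fermat curve of degree $n$ has CM. It has $6n^2$ automorphisms, and $g-1=n(n-3)/2$. The ratio is $12n/(n-3)>12$.
\end{proof}

\end{document}
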